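\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Failure of the David-Semmes property]{A note on failure of the David-Semmes property for small families of singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For integers $1\leq n<d$ we construct an Ahlfors regular, purely $n$-unrectifiable set in $\mathbb{R}^{d}$ such that any $d-2$ real odd homogeneous singular integrals are all $L^{2}$ bounded on some rotation of it. Hence a single real homogeneous kernel can characterize uniform rectifiability only for curves in the plane, and the least number of kernels that can do so in $\mathbb{R}^{d}$ is $d-1$ or $d$.
\end{abstract}

\maketitle
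\tableofcontents

\section{Introduction}

We start from the known characterization of uniform rectifiability by Riesz transforms. Let $d\geq 2$ and $0<s<d$. A measure $\mu$ on $\mathbb{R}^{d}$, whose support has more than one point, is \emph{$s$-regular} if $\mu(B(x,r))\approx r^{s}$ for $x\in\operatorname{supp}\mu$ and $0<r\leq\operatorname{diam}\operatorname{supp}\mu$. An \emph{$s$-kernel} is a real valued function $K\in C^{1}(\mathbb{R}^{d}\setminus\{0\})$ that is odd and homogeneous of degree $-s$. We say that $K$ is \emph{bounded on} $\mu$ if the operators
\begin{equation*}
T_{\varepsilon}f(x)=\int_{|x-y|>\varepsilon}K(x-y)f(y)\,d\mu(y)
\end{equation*}
are bounded on $L^{2}(\mu)$, uniformly in $\varepsilon>0$.

\begin{theorem}
\label{riesz}Let $\mu$ be an $s$-regular measure on $\mathbb{R}^{d}$. The $d$ Riesz kernels $x_{j}/|x|^{s+1}$ are all bounded on $\mu$ if and only if $s$ is an integer and $\mu$ is uniformly rectifiable.
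\end{theorem}

For the `if' part, and for the definition of uniform rectifiability, see David and Semmes \cite{DS}. We need only that it implies rectifiability. The `only if' part is due to Vihtil\"{a} \cite{Vih} for $s\notin\mathbb{Z}$, to Mattila, Melnikov and Verdera \cite{MMV} for $s=1$, and to Nazarov, Tolsa and Volberg \cite{NTV} for $s=d-1$. The remaining cases are in the recent preprint \cite{OAI}.

David and Semmes showed that the family of \emph{all} smooth odd Calder\'{o}n-Zygmund kernels detects uniform rectifiability, and raised the problem of which smaller families do. Say that a family of $s$-kernels has the \emph{David-Semmes property} if every $s$-regular measure on which all of them are bounded is uniformly rectifiable. For $s\notin\mathbb{Z}$ this means that there is no such measure. Let $N(s,d)$ be the least size of a family with this property. Theorem \ref{riesz} gives $N(s,d)\leq d$. For curves in the plane one real kernel is enough \cite{CMPT}, and for curves in $\mathbb{R}^{d}$ one Riesz kernel can be dropped \cite{MPV}. The negative results known to us, by David \cite{Dav}, Huovinen \cite{Huo}, Jaye and Nazarov \cite{JN}, and Mateu and Prat \cite{MP}, concern specially chosen kernels and give no lower bound for $N$. In particular they leave open whether some real kernel does for surfaces in $\mathbb{R}^{3}$ what $\operatorname{Re}(1/z)$ does for curves in the plane.

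We prove that there is no such kernel. More generally, \emph{every} family of $d-2$ kernels lacks the David-Semmes property, and so does every family of $d-1$ kernels when $s$ is not an integer (Theorem \ref{main}). Together with the results just quoted this gives
\begin{equation}
\begin{array}{ll}
N(s,d)=d & \text{for }s\notin\mathbb{Z},\\
N(1,d)=d-1, & \\
d-1\leq N(n,d)\leq d & \text{for integers }2\leq n<d.
\end{array}
\label{values}
\end{equation}
The lower bounds do not use Theorem \ref{riesz}. We do not decide between the two values in the last line.

We also treat the borderline case of one kernel in the plane, where the test family has been
\begin{equation*}
k_{t}(z)=\frac{(\operatorname{Re}z)^{3}}{|z|^{4}}+t\,\frac{\operatorname{Re}z}{|z|^{2}},\qquad t\in\mathbb{R}.
\end{equation*}
Boundedness of $k_{t}$ on a set of finite length implies rectifiability when $t<-\sqrt{2}$ or $t\geq-t_{0}$, for a small $t_{0}>0$ (\cite{CMPT}, \cite{Chu}, \cite{CMT1}, \cite{CMT2}). In between, only the values $t=-1$ \cite{Huo} and $t=-\frac{3}{4}$ \cite{JN} seem to have been understood, and for these the implication is false. We show that it is false for all $t\in[-1,-\frac{1}{2}]$, and for an open set of planar kernels (Theorem \ref{planar}). The other values of $t$ are not settled here.

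The idea of seeking positive measures with degenerate transforms comes from the note of Sawyer, Shen and Uriarte-Tuero \cite{SSU} on energy reversal. They defeat a whole vector of singular integrals at once by building one \emph{positive} planar measure, independent of the kernels, whose transforms are all degenerate. They then embed this measure in higher dimensions. Their examples amount to length on parallel lines and on a circle (Remark \ref{source}). Our sets repeat similar shapes over infinitely many scales. On the set built from parallel lines, a kernel is bounded as soon as two real numbers vanish. The new step is to treat the embedding as the unknown. A Borsuk-Ulam theorem on the orthogonal group supplies a position in which the numbers belonging to $d-2$ kernels vanish together.

Our first planar set is of the type used by Huovinen \cite{Huo}, and the second is essentially that of Jaye and Nazarov \cite{JN}. The use of martingale differences on Cantor sets is standard, see e.g. \cite{MT}. The topological lemma is known, see Fadell and Husseini \cite{FH}, and we include a proof in the appendix.

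\section{Failure of the David-Semmes property}

Both planar examples are random sums. Let $1=\ell_{0}>\ell_{1}>\cdots$, and let $A_{j}\subset\overline{B}(0,2\ell_{j})\subset\mathbb{R}^{2}$ be a set of $\ell_{j}/\ell_{j+1}\geq16$ points. Put
\begin{equation*}
E_{j}=\Big\{\sum_{i\geq j}a_{i}:a_{i}\in A_{i}\Big\},\qquad E=E_{0}.
\end{equation*}
Let $\mu$ be the distribution of $\sum_{i\geq0}a_{i}$, where the $a_{i}$ are independent and uniformly distributed in $A_{i}$. The sets $a_{0}+\dots+a_{j-1}+E_{j}$ are the \emph{cells of generation $j$}. We assume that for all $j$ and all distinct $a,b\in A_{j}$,
\begin{equation}
\operatorname{diam}E_{j}\leq4\ell_{j},\qquad\operatorname{dist}(a+E_{j+1},b+E_{j+1})\geq\ell_{j+1}.  \label{sep}
\end{equation}
Then the cells of generation $j$ are disjoint and have mass $\ell_{j}$.

We use Schur's test in the following form: a kernel dominated by a symmetric function $H\geq0$ gives an operator of norm at most $\sup_{z}\int H(z,w)\,d\mu(w)$. The letter $C$ denotes constants that may depend on the kernel, but not on $j$ or $\varepsilon$.

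\begin{lemma}
\label{ortho}Let $k$ be a $1$-kernel in the plane and let $\sum\delta_{j}<\infty$. Suppose that for all $j$, with $b$ ranging over $A_{j}\setminus\{a\}$,
\begin{gather}
\max_{a\in A_{j}}\ \ell_{j+1}\sum_{b}|k(a-b)|\leq C_{0},  \label{c1}\\
\max_{a\in A_{j}}\ \ell_{j+1}\sum_{b}\sup_{u,u'\in E_{j+1}}|k(a-b+u-u')-k(a-b)|\leq\delta_{j},  \label{c2}\\
\frac{1}{\#A_{j}}\sum_{a\in A_{j}}\Big|\ell_{j+1}\sum_{b}k(a-b)\Big|^{2}\leq\delta_{j}^{2}.  \label{c3}
\end{gather}
Then $k$ is bounded on $\mu$.
\end{lemma}

\begin{proof}
A pair $z=\sum a_{i}$, $w=\sum b_{i}$ has \emph{level} $j$ if $j$ is the first index with $a_{j}\neq b_{j}$. In that case $\ell_{j+1}\leq|z-w|\leq4\ell_{j}$. Let $S_{j}$ and $L_{j}$ be the operators whose kernels are $k(z-w)$ and $k(a_{j}-b_{j})$ on pairs of level $j$, and zero elsewhere. Schur's test gives $\Vert L_{j}\Vert\leq C_{0}$ and $\Vert S_{j}-L_{j}\Vert\leq\delta_{j}$. It also shows that every truncation of $S_{j}$ has norm at most $C_{0}+\delta_{j}$.

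Let $\mathbb{E}_{j}$ be averaging over the cells of generation $j$, and let $D_{j}=\mathbb{E}_{j+1}-\mathbb{E}_{j}$. We have $L_{j}\mathbb{E}_{j}f=(\mathbb{E}_{j}f)\,L_{j}1$, so $\Vert L_{j}\mathbb{E}_{j}\Vert\leq\delta_{j}$ by (\ref{c3}). Since $L_{j}^{\ast}=-L_{j}$, also $\Vert\mathbb{E}_{j}L_{j}\Vert\leq\delta_{j}$. Now
\begin{equation*}
L_{j}=\mathbb{E}_{j+1}L_{j}\mathbb{E}_{j+1}=D_{j}L_{j}D_{j}+D_{j}L_{j}\mathbb{E}_{j}+\mathbb{E}_{j}L_{j}\mathbb{E}_{j+1},
\end{equation*}
and the $D_{j}$ are mutually orthogonal projections. Hence for every $q$,
\begin{equation*}
\Big\Vert\sum_{j<q}S_{j}\Big\Vert\leq C_{0}+3\sum_{j}\delta_{j}.
\end{equation*}
The operator $T_{\varepsilon}$ keeps every level with $\ell_{j+1}>\varepsilon$ and discards every level with $4\ell_{j}\leq\varepsilon$. At most two levels remain. So $T_{\varepsilon}$ is one of these partial sums plus at most two truncated $S_{j}$.
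\end{proof}

Thus a kernel is bounded on $\mu$ when each finite set $A_{j}$ is nearly in equilibrium for it, in the sense of (\ref{c3}). We will arrange this for many kernels with the same sets $A_{j}$.

\begin{theorem}[Failure of the David-Semmes property]
\label{main}Let $d\geq2$ and $0<s<d$. There is a compactly supported $s$-regular measure $\nu$ on $\mathbb{R}^{d}$, depending only on $s$ and $d$, with the following properties.
\begin{enumerate}
\item If $s$ is an integer, then $\operatorname{supp}\nu$ is purely $s$-unrectifiable. For any $s$-kernels $K_{1},\dots,K_{d-2}$ there is a rotation $O$ such that all of them are bounded on the image measure $O_{\#}\nu$.
\item If $s$ is not an integer, such a rotation exists for any $s$-kernels $K_{1},\dots,K_{d-1}$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{count}The relations (\ref{values}) hold. In particular, there is a single $s$-kernel with the David-Semmes property if and only if $s=1$ and $d=2$.
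\end{corollary}

For the planar result, identify $\mathbb{R}^{2}$ with $\mathbb{C}$ and attach to a $1$-kernel $k$ the function
\begin{equation}
c(\zeta)=\frac{1}{\pi}\int_{0}^{2\pi}\frac{k(e^{i\theta})}{e^{i\theta}-\zeta e^{-i\theta}}\,d\theta,\qquad|\zeta|<1.  \label{symbol}
\end{equation}
The Fourier series of $k(e^{i\theta})$ converges absolutely and has only odd frequencies. Expanding in powers of $\zeta$, we see that $c$ is holomorphic in the disk, extends continuously to its closure, and satisfies $k(e^{i\theta})=\operatorname{Re}[e^{i\theta}c(e^{2i\theta})]$.

\begin{theorem}
\label{planar}Suppose that $c$ has a zero in the closed unit disk. Then there is a compact purely unrectifiable set $F\subset\mathbb{R}^{2}$ with $0<\mathcal{H}^{1}(F)<\infty$ such that $k$ is bounded on $\mathcal{H}^{1}|_{F}$. If the zero lies on the unit circle, $\mathcal{H}^{1}|_{F}$ can be taken $1$-regular.
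\end{theorem}

For $k_{t}$ we have $c(\zeta)=\frac{1}{4}(\zeta+4t+3)$, so the theorem applies exactly when $-1\leq t\leq-\frac{1}{2}$. By Rouch\'{e}'s theorem it also applies to all kernels that are uniformly close on the circle to a given $k_{t}$ with $-1<t<-\frac{1}{2}$.

We begin with the planar set built from parallel lines.

\begin{lemma}
\label{rows}There is a $1$-regular measure $\mu$ in the plane, with compact support $E$, such that:
\begin{enumerate}
\item a $1$-kernel $k$ is bounded on $\mu$ whenever
\begin{equation}
k(1,0)=0\qquad\text{and}\qquad\int_{-\infty}^{\infty}k(x,1)\,dx=0;  \label{two}
\end{equation}
\item at every $z\in E$, both the horizontal and the vertical direction are limits of directions of chords $[z,w]$ with $w\in E$ and $w\rightarrow z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $M_{j}=4^{j+1}$, $h_{j}=\ell_{j}/M_{j}$ and $\ell_{j+1}=h_{j}/M_{j}$. Define
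\begin{equation*}
A_{j}=\{(i\ell_{j+1},\,\epsilon_{i}h_{j}):0\leq i<M_{j}^{2}\},
\end{equation*}
where $\epsilon_{i}=0$ for even $i$ and $\epsilon_{i}=1$ for odd $i$. So at each stage a horizontal segment is cut into many pieces, and every second piece is lifted. The lift is large compared with the pieces and small compared with the segment. The points of $A_{j}$ form two \emph{rows}. We have $E_{j}\subset[0,\ell_{j}]\times[0,2h_{j}]$, which gives (\ref{sep}) and $\operatorname{diam}E_{j}\leq2\ell_{j}$.

\textbf{Regularity.} The first coordinate maps $\mu$ to Lebesgue measure on $[0,1]$, so $\mu(B(z,r))\leq2r$. For the lower bound let $z\in E$ and $\ell_{j+1}<r\leq\ell_{j}$, and put $J=\lceil r/(2\ell_{j+1})\rceil\leq M_{j}^{2}/2$. In the cell of generation $j$ containing $z$, choose $J$ consecutive cells of generation $j+1$ from one row, one of which contains $z$. They lie within distance $2J\ell_{j+1}\leq3r$ of $z$, and their total mass is at least $r/2$.

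\textbf{Chords.} Change only the $j^{th}$ summand of $z$. Replacing its index $i$ by $i\pm M_{j}$, which is possible for at least one sign, moves $z$ by $(\pm h_{j},0)$. Replacing $i$ by $i\pm1$ moves $z$ by $(\pm\ell_{j+1},\pm h_{j})$. Letting $j\rightarrow\infty$ proves (2).

\textbf{Boundedness.} Homogeneity and the first condition in (\ref{two}) give
\begin{equation}
|k(x,y)|\leq\frac{C|y|}{x^{2}+y^{2}},\qquad|\nabla k(x,y)|\leq\frac{C}{x^{2}+y^{2}}.  \label{size}
\end{equation}
In particular the integral in (\ref{two}) converges absolutely. Fix $a\in A_{j}$.

If $b$ is in the same row as $a$, then $a-b=(2i\ell_{j+1},0)$ with $i\neq0$, and $k(a-b)=0$. For $u,u'\in E_{j+1}$, the first coordinate of $a-b+u-u'$ is at least $|i|\ell_{j+1}$ in size, and the second is at most $2h_{j+1}$. So these $b$ contribute nothing to (\ref{c1}) and (\ref{c3}). Their contribution to (\ref{c2}) is at most
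\begin{equation*}
C\ell_{j+1}\sum_{i\neq0}\frac{h_{j+1}}{(i\ell_{j+1})^{2}}\leq\frac{C}{M_{j+1}}.
\end{equation*}

Now let $b$ run over the other row. Then
\begin{equation*}
\ell_{j+1}\sum_{b}\frac{1}{|a-b|^{2}}\leq\sum_{i\in\mathbb{Z}}\frac{\ell_{j+1}}{i^{2}\ell_{j+1}^{2}+h_{j}^{2}}\leq\frac{C}{h_{j}}.
\end{equation*}
With (\ref{size}) this proves (\ref{c1}). Since $|u-u'|\leq2\ell_{j+1}\leq\frac{1}{2}|a-b|$, it also bounds the contribution of this row to (\ref{c2}) by $C\ell_{j+1}/h_{j}=C/M_{j}$.

Finally let $x$ be the first coordinate of $a$, and put $g(x')=k(x-x',\pm h_{j})$, with the sign determined by the row of $a$. The other row has one point above each interval $[2i\ell_{j+1},(2i+2)\ell_{j+1})$ in $[0,\ell_{j})$. Therefore
\begin{equation*}
\Big|\ell_{j+1}\sum_{b}k(a-b)-\frac{1}{2}\int_{0}^{\ell_{j}}g\Big|\leq\ell_{j+1}\int_{\mathbb{R}}|g'|\leq\frac{C}{M_{j}}.
\end{equation*}
By oddness, homogeneity and the second condition in (\ref{two}), we have $\int_{\mathbb{R}}g=0$. So (\ref{size}) gives
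\begin{equation*}
\Big|\int_{0}^{\ell_{j}}g\Big|\leq\frac{Ch_{j}}{h_{j}+\min\{x,\ell_{j}-x\}}.
\end{equation*}
The mean square of the right side over $a\in A_{j}$ is at most $Ch_{j}/\ell_{j}=C/M_{j}$. Thus Lemma \ref{ortho} applies with $\delta_{j}=CM_{j}^{-1/2}$.
\end{proof}

\begin{remark}
\label{source}The angular density constructed in \cite{SSU} for kernels of degree $\alpha-2$ has Fourier coefficients $\Gamma(z)^{2}/(\Gamma(z-j)\Gamma(z+j))$ at frequency $2j$, where $z=\frac{3-\alpha}{2}$. It is therefore a multiple of $|\cos\theta|^{1-\alpha}$, which is the density produced by length on two parallel lines. This is why every transform of it has zero derivative in one direction. When $\alpha=1$ the field of a line is constant on each side of the line, and the second number in (\ref{two}) is that constant.
\end{remark}

We now pass to higher dimensions. Put $n=\lceil s\rceil$ and $\tau=s-n+1\in(0,1]$. Write points of $\mathbb{R}^{d}$ as $(z,v)\in\mathbb{R}^{d-n+1}\times\mathbb{R}^{n-1}$. For an $s$-kernel $K$ define
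\begin{equation*}
K^{\flat}(z)=\int_{\mathbb{R}^{n-1}}K(z,v)\,dv,\qquad z\neq0,
\end{equation*}
with $K^{\flat}=K$ if $n=1$. Since $s>n-1$, the integral converges, and $K^{\flat}$ is odd, $C^{1}$ and homogeneous of degree $-\tau$.

\begin{lemma}
\label{cylinder}Let $\mu$ be a finite measure on $\mathbb{R}^{d-n+1}$ with $\mu(B(z,r))\leq Cr^{\tau}$ for all $z$ and $r$. If $K^{\flat}$ is bounded on $\mu$, then $K$ is bounded on $\mu\times dv$.
\end{lemma}

\begin{proof}
We may assume $n\geq2$. Truncating $K$ to $\{|z|>\varepsilon\}$ instead of $\{|(z,v)|>\varepsilon\}$ changes the kernel by at most $C(\varepsilon+|v|)^{-s}\mathbf{1}_{\{|z|\leq\varepsilon\}}$. By Schur's test this changes the operator by at most $C\varepsilon^{n-1-s}\varepsilon^{\tau}=C$ in norm. By Plancherel's theorem in $v$, it remains to bound the operators on $L^{2}(\mu)$ with kernels $K_{\xi}(z)\mathbf{1}_{\{|z|>\varepsilon\}}$, uniformly in $\varepsilon$ and $\xi\neq0$, where
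\begin{equation*}
K_{\xi}(z)=\int K(z,v)e^{-iv\cdot\xi}\,dv.
\end{equation*}
The inequality $|e^{i\theta}-1|\leq2|\theta|^{\tau/2}$ and an integration by parts give, respectively,
\begin{equation*}
|K_{\xi}(z)-K^{\flat}(z)|\leq C|\xi|^{\tau/2}|z|^{-\tau/2},\qquad|K_{\xi}(z)|\leq C|\xi|^{-1}|z|^{-\tau-1}.
\end{equation*}
Hence
\begin{equation*}
\big|K_{\xi}(z)-K^{\flat}(z)\mathbf{1}_{\{|z|\leq1/|\xi|\}}\big|\leq\frac{C}{|z|^{\tau}}\min\Big\{(|\xi||z|)^{\tau/2},\frac{1}{|\xi||z|}\Big\}.
\end{equation*}
In Schur's test for the right side, the annulus $|z|\approx2^{i}/|\xi|$ contributes at most $C\min\{2^{i\tau/2},2^{-i}\}$, which is summable over $i\in\mathbb{Z}$. What is left is $K^{\flat}(z)\mathbf{1}_{\{\varepsilon<|z|\leq1/|\xi|\}}$. This is either zero or a difference of two truncations of $K^{\flat}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbf{e}_{1},\dots,\mathbf{e}_{d}$ be the standard basis. If $s$ is an integer, let $\mu$ be the measure of Lemma \ref{rows}, placed in the span of $\mathbf{e}_{1}$ and $\mathbf{e}_{2}$. This plane lies in the first factor $\mathbb{R}^{d-n+1}$ because $n<d$. If $s$ is not an integer, let $\mu$ be a $\tau$-regular Cantor measure on the line spanned by $\mathbf{e}_{1}$. In both cases set
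\begin{equation*}
\nu=\mu\times dv|_{[0,1]^{n-1}}.
\end{equation*}
This is a product of regular measures, so it is $s$-regular.

\textbf{Unrectifiability.} Let $s=n$ and $F=\operatorname{supp}\nu$. If $F$ had a rectifiable subset of positive $\mathcal{H}^{n}$ measure, it would have an approximate tangent $n$-plane $p+P$ at some point $p$, see \cite[Theorems 6.2 and 15.19]{Mat}. Lower regularity of $\nu$ upgrades this to $\operatorname{dist}(q-p,P)=o(|q-p|)$ as $q\rightarrow p$ in $F$. By part (2) of Lemma \ref{rows}, $P$ contains $\mathbf{e}_{1}$ and $\mathbf{e}_{2}$. It also contains the last $n-1$ basis vectors. This is impossible, since $\dim P=n$.

\textbf{Choice of the rotation.} For an $s$-kernel $K$ and $O\in O(d)$ write $k_{O}=(K\circ O)^{\flat}$, and define
\begin{equation*}
\alpha_{K}(O)=k_{O}(\mathbf{e}_{1}).
\end{equation*}
When $s$ is an integer define also
\begin{align*}
\beta_{K}(O)&=\int_{0}^{\infty}\big[k_{O}(x\mathbf{e}_{1}+\mathbf{e}_{2})-k_{O}(x\mathbf{e}_{1}-\mathbf{e}_{2})\big]\,dx\\
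&=\int_{0}^{\infty}\big[k_{O}(x\mathbf{e}_{1}+\mathbf{e}_{2})+k_{O}(-x\mathbf{e}_{1}+\mathbf{e}_{2})\big]\,dx.
\end{align*}
The first form shows that the integrand is at most $C(1+x)^{-2}$ in size, uniformly in $O$. So $\alpha_{K}$ and $\beta_{K}$ are continuous on $O(d)$.

Consider the effect of changing the sign of one column of $O$. The first column reverses the sign of $\alpha_{K}$ and preserves $\beta_{K}$, by the second form. The second column reverses the sign of $\beta_{K}$, by the first form, and preserves $\alpha_{K}$. Every other column preserves both, since it either does not enter or is absorbed by a change of variables in $v$.

If $s$ is an integer, apply Lemma \ref{BU} of the appendix with
\begin{equation*}
f_{1}=(\alpha_{K_{1}},\dots,\alpha_{K_{d-2}},0),\qquad f_{2}=(\beta_{K_{1}},\dots,\beta_{K_{d-2}}),
\end{equation*}
and the remaining $f_{i}$ equal to zero. We obtain one $O$ at which all these numbers vanish. For each of our kernels, the restriction of $k_{O}$ to the plane of $\mu$ then satisfies (\ref{two}). So $k_{O}$ is bounded on $\mu$ by Lemma \ref{rows}.

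If $s$ is not an integer, apply Lemma \ref{BU} with $f_{1}=(\alpha_{K_{1}},\dots,\alpha_{K_{d-1}})$ and the other $f_{i}$ zero. Then each $k_{O}$ vanishes on the line that carries $\mu$, so it is trivially bounded on $\mu$.

In either case Lemma \ref{cylinder} shows that each $K_{i}\circ O$ is bounded on $\mu\times dv$, and hence on $\nu$. That is, each $K_{i}$ is bounded on $O_{\#}\nu$. Changing the sign of a column if necessary, we may take $\det O=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
The lower bounds are Theorem \ref{main}, and $N\leq d$ is Theorem \ref{riesz}. It remains to see that $N(1,d)\leq d-1$. We recall the argument, which is that of \cite{MPV}.

Let $R_{j}(x)=x_{j}/|x|^{2}$, and let $p_{j}(x,y,z)$ be the sum of $R_{j}(x-y)R_{j}(x-z)$ over the six permutations of three distinct points. For collinear points $p_{j}=0$. Otherwise Melnikov's identity gives $p_{j}=|\Pi\mathbf{e}_{j}|^{2}/(2\rho^{2})$. Here $\rho$ is the circumradius, and $\Pi$ is the orthogonal projection onto the plane parallel to the triangle. Since $\sum_{j}|\Pi\mathbf{e}_{j}|^{2}=2$, we get
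\begin{equation*}
0\leq p_{d}\leq p_{1}+\dots+p_{d-1}.
\end{equation*}
For a $1$-regular measure $\mu$ and a cube $Q$, the Melnikov-Verdera formula (see \cite[Chapter 3]{Tol}) reads
\begin{equation*}
\int_{Q}|R_{j,\varepsilon}\mathbf{1}_{Q}|^{2}\,d\mu=\frac{1}{6}\iiint p_{j}\,d\mu\,d\mu\,d\mu+O(\mu(Q)),
\end{equation*}
where the integral is over triples in $Q$ with mutual distances greater than $\varepsilon$. So if $R_{1},\dots,R_{d-1}$ are bounded on $\mu$, then $R_{d}$ satisfies the cube testing condition. By the $T1$ theorem \cite[Chapter 9]{Tol}, $R_{d}$ is bounded on $\mu$, and Theorem \ref{riesz} applies.
\end{proof}

\begin{remark}
A family with $d$ members and no common zero need not have the David-Semmes property either. In $\mathbb{R}^{3}$, the $2$-kernels
\begin{equation*}
\frac{x_{1}(|x|^{2}-3x_{3}^{2})}{|x|^{5}},\qquad\frac{x_{2}(|x|^{2}-3x_{3}^{2})}{|x|^{5}},\qquad\frac{x_{3}}{|x|^{3}}
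\end{equation*}
have no common zero, yet each has $K^{\flat}\equiv0$. By Lemma \ref{cylinder} they are all bounded on $\nu$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{planar} for a zero on the circle]
The kernel $k(e^{i\phi}z)$ corresponds to the function $e^{i\phi}c(e^{2i\phi}\zeta)$, so after a rotation we may assume $c(1)=0$. Then $k(1,0)=\operatorname{Re}c(1)=0$, and so $|k(e^{i\theta})|\leq C|\sin\theta|$. For $0<r<1$ we have
\begin{equation*}
\operatorname{Im}\frac{1}{e^{i\theta}-re^{-i\theta}}=\frac{-(1+r)\sin\theta}{(1-r)^{2}\cos^{2}\theta+(1+r)^{2}\sin^{2}\theta},
\end{equation*}
which is at most $1/|\sin\theta|$ in size. Let $r\rightarrow1$ in (\ref{symbol}), use dominated convergence, and substitute $x=\cot\theta$. This gives
\begin{equation*}
0=\operatorname{Im}c(1)=-\frac{1}{\pi}\int_{0}^{\pi}\frac{k(e^{i\theta})}{\sin\theta}\,d\theta=-\frac{1}{\pi}\int_{-\infty}^{\infty}k(x,1)\,dx.
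\end{equation*}
So (\ref{two}) holds, and $k$ is bounded on the measure $\mu$ of Lemma \ref{rows}. We saw in the proof of Theorem \ref{main} that its support $E$ is purely unrectifiable. By regularity, $\mu$ is comparable to $\mathcal{H}^{1}|_{E}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar} for a zero inside the disk]
Let $c(\zeta)=0$ with $|\zeta|<1$, and let $L$ be the inverse of the real linear map $z\mapsto z-\zeta\overline{z}$. For a function $G$ homogeneous of degree $-2$,
\begin{equation*}
\int_{0}^{2\pi}G(Le^{i\theta})\,d\theta=|\det L|^{-1}\int_{0}^{2\pi}G(e^{i\theta})\,d\theta.
\end{equation*}
Taking $G(z)=k(z)/(z-\zeta\overline{z})$ shows that $\int_{0}^{2\pi}k(Le^{i\theta})e^{-i\theta}\,d\theta=0$.

It suffices to find a set for $k\circ L$ and to take its image under $L$. Indeed, a linear map preserves pure unrectifiability and changes length by a bounded factor. It changes the truncated kernel by at most $C\varepsilon^{-1}\mathbf{1}_{\{|z|\leq C\varepsilon\}}$, which is harmless for the measure below by Schur's test. So we may assume that
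\begin{equation*}
\int_{\mathbb{S}^{1}}k(\omega)\,\omega\,d\omega=0.
\end{equation*}
For $|z|\leq R$, polar coordinates about $z$ then give
\begin{equation}
\int_{B(0,R)}k(z-w)\,dw=\int_{\mathbb{S}^{1}}k(\omega)\Big(z\cdot\omega+\sqrt{R^{2}-|z|^{2}+(z\cdot\omega)^{2}}\Big)\,d\omega=0,  \label{disk}
\end{equation}
because the square root is even in $\omega$.

\textbf{The set.} Put $M_{j}=4^{j+2}$ and $\eta_{j}=\ell_{j}/M_{j}$. Define
\begin{equation*}
A_{j}=\eta_{j}\mathbb{Z}^{2}\cap\overline{B}(0,\ell_{j}),\qquad\ell_{j+1}=\ell_{j}/\#A_{j}.
\end{equation*}
Since $\#A_{j}\geq M_{j}^{2}$, we have $\ell_{j+1}\leq\eta_{j}/M_{j}=\eta_{j}^{2}/\ell_{j}$. Also $E_{j}\subset\overline{B}(0,2\ell_{j})$, so $\operatorname{diam}E_{j+1}\leq\eta_{j}/4$. Hence distinct cells of generation $j+1$ are at distance at least $12\ell_{j+1}$, and (\ref{sep}) holds.

A ball of radius $r\in(\ell_{j+1},\ell_{j}]$ meets at most one cell of generation $j$, and at most $C(1+r/\eta_{j})^{2}$ cells of generation $j+1$. Therefore
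\begin{equation}
\mu(B(z,r))\leq C(\ell_{j+1}+r^{2}/\ell_{j})\leq Cr.  \label{growth}
\end{equation}
Covering by cells shows that $\mathcal{H}^{1}|_{E}\leq4\mu$. Together with (\ref{growth}), this makes the two measures comparable. Taking $r=\eta_{j}$ in (\ref{growth}) gives $\mu(B(z,r))/r\leq C/M_{j}$. So $E$ has lower density zero at every point, and is purely unrectifiable.

\textbf{Boundedness.} For $a\in A_{j}$ we have
\begin{equation*}
\sum_{b}|a-b|^{-1}\leq CM_{j}/\eta_{j},\qquad\sum_{b}|a-b|^{-2}\leq C\eta_{j}^{-2}\log M_{j}.
\end{equation*}
The first bound gives (\ref{c1}). The second shows that the left side of (\ref{c2}) is at most $CM_{j}^{-2}\log M_{j}$.

Let $U$ be the union of the squares of side $\eta_{j}$ centered at the points of $A_{j}$. The square centered at $a$ contributes zero to $\int_{U}k(a-w)\,dw$ by oddness, so the second bound also gives
\begin{equation*}
\Big|\eta_{j}^{2}\sum_{b}k(a-b)-\int_{U}k(a-w)\,dw\Big|\leq C\eta_{j}\log M_{j}.
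\end{equation*}
The symmetric difference of $U$ and $B(0,\ell_{j})$ has area at most $C\ell_{j}\eta_{j}$, and $\int_{S}|a-w|^{-1}dw\leq C|S|^{1/2}$ for every measurable set $S$. So by (\ref{disk}) the integral over $U$ is at most $C\ell_{j}M_{j}^{-1/2}$ in size. Multiplying by $\ell_{j+1}/\eta_{j}^{2}\leq1/\ell_{j}$, we obtain
\begin{equation*}
\Big|\ell_{j+1}\sum_{b}k(a-b)\Big|\leq CM_{j}^{-1/2}.
\end{equation*}
Thus Lemma \ref{ortho} applies with $\delta_{j}=CM_{j}^{-1/2}$.
\end{proof}

\section{Appendix}

Here is the Borsuk-Ulam theorem that was used to choose the rotation.

\begin{lemma}
\label{BU}For $1\leq i\leq d-1$ let $f_{i}:O(d)\rightarrow\mathbb{R}^{d-i}$ be continuous. Suppose that $f_{i}$ changes sign when the $i^{th}$ column of the matrix changes sign, and is unchanged when any other column does. Then $f_{1},\dots,f_{d-1}$ have a common zero.
\end{lemma}

\begin{proof}
The group $G=\{\pm1\}^{d}$ acts freely on $O(d)$ by changing the signs of columns. The quotient $X$ is a closed manifold of dimension $D=d(d-1)/2$. Let $G$ act on $\mathbb{R}^{D}=\mathbb{R}^{d-1}\times\dots\times\mathbb{R}^{1}$, with the $i^{th}$ sign multiplying the $i^{th}$ factor. The maps $f=(f_{1},\dots,f_{d-1})$ in the lemma are precisely the continuous sections of the vector bundle $(O(d)\times\mathbb{R}^{D})/G$ over $X$. This bundle has rank $D$. By the homotopy invariance of intersection numbers modulo $2$ \cite[Chapter 2]{GP}, all smooth sections transverse to the zero section have the same number of zeros modulo $2$.

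Consider the section that lists the entries below the diagonal,
\begin{equation*}
g_{i}(O)=(O_{i+1,i},\dots,O_{d,i}).
\end{equation*}
It vanishes exactly when $O$ is upper triangular. An upper triangular orthogonal matrix is diagonal, so $g$ has exactly one zero in $X$, namely the class of the identity. Its derivative there sends a skew-symmetric matrix to its entries below the diagonal, which is an isomorphism. So the number of zeros is odd for every transverse section.

If $f$ had no zero, then by compactness a close smooth approximation of $f$ would have none. That approximation would be a transverse section with an even number of zeros, a contradiction.
\end{proof}

With Lemma \ref{BU} established, the proof of Theorem \ref{main} is complete.

\end{document}
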